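\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ve}{\varepsilon}

\title{Simplicial volume and positive scalar curvature at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that a complete oriented manifold with uniformly positive scalar curvature and spin universal cover has zero simplicial volume, and that the simplicial volume is finite if the curvature condition holds only outside a compact set. Nothing further is assumed about the geometry or the topology at infinity. We give applications to manifolds with boundary and to stable minimal hypersurfaces.
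\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article, we establish the version for open manifolds of Gromov's vanishing conjecture for the simplicial volume, when the universal cover is spin. The simplicial volume $\|X\|\in[0,\infty]$ of a connected oriented manifold $X$ without boundary is the infimum of the $\ell^1$-norms of the locally finite real singular cycles representing its fundamental class \cite{Gro82}. Our main result is the following.

\begin{Thm}\label{thm:main}
Let $X$ be a connected oriented complete Riemannian manifold without boundary whose universal cover is spin. Suppose that there are a compact set $Z\subset X$ and constants $\kappa>0$ and $0\le\alpha<4$ such that
\begin{equation}\label{eq:hyp}
\int_X\big(\alpha|du|^2+\Sc\,u^2\big)\ \ge\ \kappa\int_Xu^2
\qquad\text{for all }u\in C_c^\infty(X\setminus Z).
\end{equation}
Then $\|X\|<\infty$. If $Z$ is empty, then $\|X\|=0$.
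\end{Thm}

For $\alpha=0$, condition \eqref{eq:hyp} says that $\Sc\ge\kappa$ outside $Z$. The condition also holds if $\Sc\ge0$ and the bottom of the spectrum of the Laplacian is positive. The manifold may have infinite volume, unbounded curvature and ends of infinite topological type.

The bound $\alpha<4$ cannot be replaced by a larger one that is independent of the dimension. Indeed, let $(Y,g_Y)$ be a closed oriented hyperbolic manifold of dimension $n-1\ge2$. Then $Y\times\R$ has infinite simplicial volume, while the metric $dt^2+\cosh^2t\,g_Y$ satisfies \eqref{eq:hyp} outside a compact set for every $\alpha>4n/(n-1)$.

Gromov conjectured that closed manifolds of positive scalar curvature have zero simplicial volume (cf.\ \cite{Gro86}). Ma, Wang, Xie, Yu and Zhu proved this when the universal cover is spin \cite{MWXYZ1}, and their theorem is the closest predecessor of ours. The general closed case follows from OpenAI's theorem that such manifolds are rationally inessential \cite{OAI}; see also \cite{MWXYZ2}. For open manifolds, Cucinotta, Magnabosco and Semola obtained the vanishing under nonnegative Ricci curvature \cite{CMS}. Wang, Xie and Yu developed an $\ell^1$-index theory for compact manifolds whose boundary has sufficiently large scalar curvature \cite{WXY}. As far as we know, the vanishing in Theorem \ref{thm:main} was open in general dimensions even for cylindrical ends.

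The simplicial volume of an open manifold depends on the fundamental groups of all complements of compact sets, and the maps between these groups need not be injective. Passing to doubles loses this information. For instance, the double of a handlebody of genus two has positive scalar curvature, whereas the interior of the handlebody has infinite simplicial volume. An index theory for such towers of groups was introduced by Chang, Weinberger and Yu \cite{CWY}; see also \cite{WeXY}.

The lack of injectivity also affects the usual pairing of indices with group cocycles \cite{CM}. That pairing is built from the canonical trace, whose pullback under a homomorphism picks up the delocalized traces of all conjugacy classes in the kernel. We resolve this by constructing a map from cyclic chains to $\ell^1$-chains which is defined on all conjugacy classes and is natural for all homomorphisms. It exists because the fundamental group of a circle is amenable. The second ingredient is a supremum norm bound for the inverse of the Dirac operator on coverings of compact shells, with a constant independent of the shell. Both the spin condition and the strict inequality $\kappa>0$ are used in the proof. We do not settle the nonspin case, nor the case where only $\Sc\ge0$ is assumed.

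Section \ref{sec:prelim} collects facts about $\ell^1$-homology and gives a homological criterion for the finiteness and the vanishing of $\|X\|$. In Section \ref{sec:main}, we construct an $\ell^1$-index class, identify it with a nonzero multiple of the fundamental class, and prove Theorem \ref{thm:main}. Section \ref{sec:app} contains the applications.

\section{Preliminary}\label{sec:prelim}

In this section, we fix the topological setting. Chains have complex coefficients. This does not change $\|X\|$, since one can take real parts. We write $n=\dim X$ and fix a smooth triangulation of $X$ with ordered vertices. The \emph{carrier} of a point is the smallest simplex containing it.

\subsection{Simplicial volume and $\ell^1$-homology}

For a space $U$, let $C_*^{\ell^1}(U)$ be the $\ell^1$-completion of the singular chain complex. For a groupoid $\Pi$, let $B_*(\Pi)$ be the $\ell^1$-completion of the chain complex of its nerve.

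For a subcomplex $U\subset X$, let $\Pi(U)$ be its fundamental groupoid, with the vertices of $U$ as objects. Join every point of $X$ by a segment to a chosen vertex of its carrier. Recording the homotopy classes of the edges of a singular simplex then gives a bounded chain map
\[
\nu:C_*^{\ell^1}(U)\longrightarrow B_*(\Pi(U)),
\]
which is natural for inclusions of subcomplexes. We use two known facts.
\begin{enumerate}
\item[(F1)] If $\Pi$ is connected and has amenable vertex groups, then the augmented complex $B_*(\Pi)\to\C$ is exact.
\item[(F2)] If $U$ has finitely many components, then $\nu$ induces an isomorphism in homology.
\end{enumerate}
The dual statements in bounded cohomology are proved in \cite{Gro82,Iva}. They pass to $\ell^1$-homology by the duality theorems of \cite{MM,Loh}.

\begin{Lem}\label{lem:product}
Let $Y$ be a closed connected oriented manifold with $\|Y\|>0$. Then $\|X\|\le C_Y\|X\times Y\|$ for a constant $C_Y<\infty$.
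\end{Lem}

\begin{proof}
This is due to Gromov \cite{Gro82}. Choose a bounded cocycle $c$ on $Y$ with $c[Y]=1$. If $z$ is a locally finite fundamental cycle of $X\times Y$, then $(\mathrm{pr}_X)_*(z\cap\mathrm{pr}_Y^*c)$ is locally finite, because $\mathrm{pr}_X$ is proper. It is a fundamental cycle of $X$ up to sign, and its norm is at most $\|c\|_\infty|z|_1$.
\end{proof}

\subsection{Towers of complexes}\label{subsec:tower}

Let $X=U_0\supset U_1\supset\cdots$ be subcomplexes with relatively compact complements, such that every compact set meets only finitely many $U_j$. Each $U_j$ has finitely many components. Put $\Pi_j=\Pi(U_j)$. All maps induced by the inclusions $U_{j+1}\subset U_j$ are denoted by $\pi$.

For a tower of chain complexes $C^0\xleftarrow{\pi}C^1\xleftarrow{\pi}\cdots$, define
\[
T_q(C^\bullet)=\prod_{j\ge0}C^j_q\times\prod_{j\ge1}C^j_{q-1},\qquad
\partial(z,y)=\big(\partial z_j-y_j+\pi y_{j+1},\ -\partial y_j\big),
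\]
where $y_0=0$. The factor $C^0$ is a subcomplex. Since $T(C^\bullet)$ is the mapping cone of a map between products, a map of towers which is a quasi-isomorphism at every level induces a quasi-isomorphism on $T$. We set
\[
\mathcal H_n=H_n\big(T(B_*(\Pi_\bullet))\big),
\]
and write $\mathcal H_n^0\subset\mathcal H_n$ for the image of $H_n(B_*(\Pi_0))$. By (F2), we may use $C_*^{\ell^1}(U_\bullet)$ in place of $B_*(\Pi_\bullet)$.

Let $\zeta$ be the simplicial fundamental cycle of $X$. Put $\zeta_0=\zeta$, and for $j\ge1$ choose a chain $\zeta_j$ in $U_j$ which differs from $\zeta$ by a finite chain. Then $(\zeta_j-\zeta_{j+1},\partial\zeta_j)$ is a cycle of $T$. Changing $\zeta_j$ by finite chains $c_j$ changes this cycle by $\partial(0,-c)$. We therefore obtain a well-defined class $[X]\in\mathcal H_n$.

\begin{Prop}\label{prop:criterion}
If $[X]\in\mathcal H_n^0$, then $\|X\|<\infty$. If $[X]=0$, then $\|X\|=0$.
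\end{Prop}

\begin{proof}
By assumption there are $\ell^1$-chains $\beta_j,c_j$ in $U_j$, with $c_0=0$, and an $\ell^1$-cycle $w$ in $X$, such that
\[
\zeta_j-\zeta_{j+1}=\delta_{j0}\,w+\partial\beta_j-c_j+c_{j+1}.
\]
In the second case $w=0$. A singular simplex lies in only finitely many $U_j$, so we may sum over $j$ coefficient by coefficient. This gives $\zeta=w+\sum_j\partial\beta_j$.

Given $\delta>0$, choose finite chains $\beta_j'$ in $U_j$ with $|\beta_j-\beta_j'|_1\le2^{-j}\delta$. The chain $\sum_j\beta_j'$ is locally finite. Hence
\[
\zeta-\partial\sum_j\beta_j'=w+\sum_j\partial(\beta_j-\beta_j')
\]
is a locally finite fundamental cycle, of norm at most $|w|_1+2(n+2)\delta$.
\end{proof}

\section{The $\ell^1$-index class}\label{sec:main}

In this section, we express $[X]$ through the Dirac operator and prove Theorem \ref{thm:main}. We may assume that \emph{$n$ is even and $n\ge4$}. Indeed, let $Y$ be a closed oriented hyperbolic manifold of dimension two or three, rescaled so that $\Sc_Y\ge-\kappa/2$. Then $X\times Y$ satisfies the hypotheses with the compact set $Z\times Y$, and Lemma \ref{lem:product} applies.

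\subsection{From cyclic chains to $\ell^1$-chains}

In this subsection, we construct the natural map mentioned in the introduction. Arrows are composed from left to right. For a groupoid $\Pi$, let $N_q^{\rm cyc}(\Pi)$ be the set of tuples $(\gamma_0,\dots,\gamma_q)$, where $\gamma_i$ is an arrow from $x_{i-1}$ to $x_i$ and $x_{-1}=x_q$. Set
\begin{align*}
t(\gamma_0,\dots,\gamma_q)&=(-1)^q(\gamma_q,\gamma_0,\dots,\gamma_{q-1}),\\
b(\gamma_0,\dots,\gamma_q)&=\sum_{i=0}^{q-1}(-1)^i(\gamma_0,\dots,\gamma_i\gamma_{i+1},\dots,\gamma_q)
+(-1)^q(\gamma_q\gamma_0,\gamma_1,\dots,\gamma_{q-1}).
\end{align*}
As usual, $b$ descends to a differential on $C_q^\lambda(\Pi)=\ell^1(N_q^{\rm cyc}(\Pi))/\operatorname{im}(1-t)$.

\begin{Prop}\label{prop:Phi}
There is a chain map $\Phi:C_*^\lambda(\Pi)\to B_*(\Pi)$, bounded in each degree and natural for all functors between groupoids, which in degree zero sends a loop to its base object.
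\end{Prop}

\begin{proof}
We use acyclic models. Let $M_q$ be the free groupoid on an oriented cycle with $q+1$ edges, and let $\iota_q\in N_q^{\rm cyc}(M_q)$ be the tuple of these edges. An element $\sigma\in N_q^{\rm cyc}(\Pi)$ is the same as a functor $\sigma:M_q\to\Pi$. The groupoid $M_q$ is connected and has infinite cyclic vertex groups.

Suppose that $\Phi$ is defined in degrees less than $q$, where $q\ge1$. Then $\Phi(b\iota_q)$ is a cycle in the augmented complex $B_*(M_q)$. By (F1), it equals $\partial m_q$ for some $m_q\in B_q(M_q)$. The rule $\Phi'(\sigma)=\sigma_*m_q$ defines a natural map on $\ell^1(N_q^{\rm cyc}(\Pi))$ of norm at most $|m_q|_1$, and $\partial\Phi'=\Phi b$. Since $\Phi b\,t=\Phi b$, the map
\[
\Phi=\frac1{q+1}\sum_{i=0}^q\Phi't^i
\]
has the same properties, and it descends to $C^\lambda_q(\Pi)$.
\end{proof}

\subsection{Algebras of kernels}

Let $S=S^+\oplus S^-$ be the spinor bundle of the universal cover $\widetilde X$. We denote its grading by $\ve$, Clifford multiplication by $c$, and the Dirac operator by $D$. Each deck transformation lifts to $S$, uniquely up to sign. Consequently, if a path $\gamma$ in $X$ lifts to a path from $\tilde x$ to $\tilde y$, the space $\mathcal E_\gamma=\operatorname{Hom}(S_{\tilde y},S_{\tilde x})$ is canonically independent of the lift. Elements of these spaces can be composed along concatenated paths. If $\gamma$ is a loop which is contractible in $X$, then $\mathcal E_\gamma$ has a trace.

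A \emph{kernel on $U$}, where $U\subset X$ is a subcomplex or an open set, is a measurable assignment $\gamma\mapsto k(\gamma)\in\mathcal E_\gamma$ on the homotopy classes of paths in $U$ with arbitrary fixed endpoints. Equivalently, it is an invariant integral kernel on the universal covers of the components of $U$. Kernels which agree almost everywhere are identified. Fix a smooth positive function $\omega$ on $X$, to be specified in Subsection \ref{subsec:shell}, and put
\[
|k|(x,y)=\frac{\omega(y)}{\omega(x)}\sum_{\gamma:\,x\to y}|k(\gamma)|,\qquad
\|k\|=\operatorname*{ess\,sup}_x\int|k|(x,y)\,dy,
\]
\[
\|k\|_I=\inf\Big\{\int H\ :\ |k|(x,y)\le H(y)\text{ almost everywhere}\Big\}.
\]
For the composition of kernels one has $\|kk'\|\le\|k\|\|k'\|$, and both $\|kk'\|_I$ and $\|k'k\|_I$ are at most $\|k\|_I\|k'\|$. Moreover $\|k\|\le\|k\|_I$.

We use two versions of an algebra $A_j$ of kernels on $U_j$ with an ideal $I_j$.
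\begin{enumerate}
\item[(P)] $A_j$ consists of the kernels for which $|k|$ is locally bounded and properly supported, and $I_j$ of those for which $|k|$ is bounded and compactly supported.
\item[(B)] $A_j$ is the Banach algebra $\{\|k\|<\infty\}$, and $I_j$ is the Banach ideal $\{\|k\|_I<\infty\}$.
\end{enumerate}
In both versions, summation over the path classes with a given image defines homomorphisms $\pi:A_{j+1}\to A_j$. They preserve the ideals and increase neither norm.

Let $C_q(A_j)$ be the quotient of the algebraic tensor power $A_j^{\otimes(q+1)}$ by the signed cyclic relation and by the relations which move $\ve$ between cyclically adjacent factors. It is a complex under the Hochschild differential $b$. We write $\langle k_0,\dots,k_q\rangle$ for the class of a tensor. A chain is \emph{relative} if it is a sum of such classes, each with at least one entry in $I_j$. The relative chains form a subcomplex.

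For $q\ge1$, associate to $k_0\otimes\dots\otimes k_q$ the density
\begin{equation}\label{eq:density}
\tr\big(k_0(\gamma_0)\cdots k_q(\gamma_q)\big)\,dx_0\cdots dx_q
\end{equation}
on the cyclic tuples of path classes $\gamma_i:x_{i-1}\to x_i$ in $U_j$. Here the density is declared to be zero unless $\gamma_0\cdots\gamma_q$ is contractible in $X$. We do not require this loop to be contractible in $U_j$. The signed cyclic average of \eqref{eq:density} depends only on $\langle k_0,\dots,k_q\rangle$. It is integrable for relative chains. This is clear in version (P). In version (B) the factors $\omega$ cancel, and if for instance $k_0\in I_j$, then integrating successively in $x_q,\dots,x_0$ bounds the total mass by
\begin{equation}\label{eq:mass}
2^{n/2}\,\|k_0\|_I\,\|k_1\|\cdots\|k_q\|.
\end{equation}

Choose a smooth partition of unity $(p_v)$, indexed by the vertices, with $\supp p_v$ in the open star of $v$. If $p_v(x)\ne0$, then $v$ is a vertex of the carrier of $x$. In \eqref{eq:density}, move each $x_i$ along a segment to a vertex $v_i$, with weight $p_{v_i}(x_i)$, and integrate. This turns a relative chain into an element of $C_q^\lambda(\Pi_j)$, which we call its \emph{realization}. By Fubini's theorem and $\sum_vp_v=1$, realization commutes with $\pi$ and with $b$ in the positive degrees used below. We write $\widehat\xi\in B_q(\Pi_j)$ for the image under $\Phi$ of the realization of $\xi$.

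\subsection{The class of an admissible sequence}

Let $e=(1-\ve)/2$. For a kernel $a$, put
\[
\theta(a)=(e+a)^2-(e+a)=a^2-\tfrac12(\ve a+a\ve),\qquad
\ch a=\langle a,\dots,a\rangle\in C_n(A_j).
\]
Because $n-1$ is odd, the defining relations give $\langle a\ve,a,\dots,a\rangle=-\langle\ve a,a,\dots,a\rangle$ in degree $n-1$. Hence
\begin{equation}\label{eq:bch}
b\ch a=(n+1)\langle a^2,a,\dots,a\rangle=(n+1)\langle\theta(a),a,\dots,a\rangle.
\end{equation}

\begin{Def}
A sequence $\mathbf a=(a_j)_{j\ge0}$ with $a_j\in A_j$ is \emph{admissible} if
\[
\theta(a_0)=0,\qquad\theta(a_j)\in I_j,\qquad a_j-\pi a_{j+1}\in I_j\qquad(j\ge0).
\]
The chains $z_j=\ch a_j-\pi\ch a_{j+1}$ and $y_j=b\ch a_j$ are then relative, and $y_0=0$. We denote by $[\mathbf a]\in\mathcal H_n$ the class of the cycle $(\widehat z_j,\widehat y_j)$.
\end{Def}

If a sequence is admissible in version (P) and all $\|a_j\|$ are finite, then it is admissible in version (B) and has the same class.

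\begin{Lem}\label{lem:invariance}
\begin{enumerate}
\item If $\mathbf a,\mathbf a'$ are admissible and $a_j-a_j'\in I_j$ for all $j$, then $[\mathbf a]-[\mathbf a']\in\mathcal H_n^0$. If also $a_0=a_0'$, then $[\mathbf a]=[\mathbf a']$.
\item Let $\mathbf a(s)$, $0\le s\le1$, be a path of admissible sequences. In version {\rm(P)}, assume that each $a_j(s)$ is polynomial in $s$. In version {\rm(B)}, assume that $a_j(s)$ is $C^1$ in $A_j$, and that $\theta(a_j(s))$ and $a_j(s)-\pi a_{j+1}(s)$ are $C^1$ in $I_j$. Then $[\mathbf a(s)]$ is constant.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The chains $c_j=\ch a_j-\ch a_j'$ are relative, and $c_0$ is a cycle by \eqref{eq:bch}. The two cycles in $T$ differ by $\widehat c_0+\partial(0,(-\widehat c_j)_{j\ge1})$.

(2) Fix $j$, and write $a=a_j(s)$, $\theta=\theta(a)$ and $F=a-\ve/2$. Then $F^2=\frac14+\theta$ and $\dot\theta=\dot aF+F\dot a$. The element $w=[\dot a,F]\in A_j$ therefore satisfies
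\[
[w,F]=\dot a+2(\dot a\theta+\theta\dot a)-(F\dot\theta+\dot\theta F).
\]
Expand the boundary of the $(n+1)$-chain $\langle w,a,\dots,a\rangle$ and substitute $a^2=\frac12(\ve a+a\ve)+\theta$. The terms containing $\ve$ telescope, and we obtain
\[
b\langle w,a,\dots,a\rangle=\langle[w,F],a,\dots,a\rangle+\sum_{i=1}^n(-1)^i\langle w,a,\dots,\theta,\dots,a\rangle,
\]
with $\theta$ in position $i$. Put $\tau_j=(n+1)\langle w,a,\dots,a\rangle$. It follows that
\[
(n+1)\langle\dot a,a,\dots,a\rangle=b\tau_j+\eta_j,
\]
where every term of $\eta_j$ contains $\theta$ or $\dot\theta$. Thus $\eta_j$ is relative and $\eta_0=0$. The chain $\tau_j-\pi\tau_{j+1}$ is relative as well. The left side of the last identity is the formal derivative of $\ch a$, so
\[
\frac d{ds}\,(\widehat z_j,\widehat y_j)=\partial\Big((\tau_j-\pi\tau_{j+1})^{\wedge},\ -\widehat\eta_j\Big).
\]
In version (P), all these chains are polynomial in $s$. In version (B), estimate \eqref{eq:mass} justifies the differentiation and shows that the chains on the right are continuous in the $\ell^1$-norm. Integrating in $s$, separately for each $j$, proves the claim.
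\end{proof}

\subsection{A formula for the fundamental class}

In this subsection, we compute the class given by a local parametrix. For a parametrix $Q$ of $D^+$, put $S_0=1-QD^+$, $S_1=1-D^+Q$ and
\begin{equation}\label{eq:R}
R(Q)=\begin{pmatrix}S_0^2&QS_1(1+S_1)\\ S_1D^+&-S_1^2\end{pmatrix}.
\end{equation}
The relations $D^+S_0=S_1D^+$ and $S_0Q=QS_1$ give $\theta(R(Q))=0$.

We need the top degree case of the localized index theorem of Connes and Moscovici \cite[Theorem 3.9]{CM}. Let $M$ be a closed spin manifold of even dimension $n$, and let $\varphi$ be a smooth antisymmetric Alexander--Spanier $n$-cocycle on $M$. If $Q$ is a pseudodifferential parametrix supported sufficiently close to the diagonal, then $R=R(Q)$ satisfies
\begin{equation}\label{eq:CM}
\int_{M^{n+1}}\tr\big(R(x_0,x_1)\cdots R(x_n,x_0)\big)\varphi(x_0,\dots,x_n)\,dx=c_n\langle[\varphi],[M]\rangle,
\end{equation}
with a universal constant $c_n\ne0$.

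Let $E$ be an invariant pseudodifferential parametrix of $D^+$ on $\widetilde X$, patched from parametrices on small balls of $X$. We regard $E$ and $R(E)$ as supported on short paths. For $j\ge1$, let $\chi_j$ be the characteristic function of the complement of a sufficiently large compact set, and let $\chi_0=1$. The kernels $\chi_jR(E)\chi_j$ on $U_j$ form an admissible sequence $\mathbf a_E$ in version (P). By Lemma \ref{lem:invariance}(1), its class does not depend on the $\chi_j$.

\begin{Prop}\label{prop:local}
If the support of $E$ is sufficiently close to the diagonal, then $[\mathbf a_E]=m[X]$ for some $m\ne0$.
\end{Prop}

\begin{proof}
The sets $\supp p_v$ are compact and form a locally finite family. We may thus arrange that a loop made of $n+1$ paths from the support of $R(E)$ lies in the open star of $v$ whenever it meets $\supp p_v$. When such a loop is moved to vertices, these vertices span a simplex, and the resulting paths are homotopic to its edges within their closed stars. We take the compact sets defining the $\chi_j$ so large that all stars which occur at level $j$ lie in $U_j$.

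For a subcomplex $U$, let $L_q(U)$ be the span of the $(q+1)$-tuples of vertices belonging to a common simplex of $U$, modulo signed cyclic permutations. There are two chain maps $L_*(U)\to B_*(\Pi(U))$. The first joins consecutive vertices by edges and applies $\Phi$. The second passes to oriented simplicial chains and applies $\nu$. Both are natural for subcomplexes, and they agree in degree zero. The augmented complex $B_*(\Pi(\sigma))$ is exact for every simplex $\sigma$. The acyclic carrier argument, with averaging over cyclic permutations, therefore gives a chain homotopy between the two maps which is natural for subcomplexes. Hence they induce the same map on the homology of $T$.

By the first paragraph, the realization of $\ch(\chi_jR(E)\chi_j)$ makes sense as a locally finite chain of the complex $L_*(U_j)$, and the realizations of $z_j$ and $y_j$ come from finite chains of this complex. For $j=0$, the associated oriented simplicial chain is a locally finite $n$-cycle by \eqref{eq:bch}, so it equals $m\zeta$ for some $m\in\C$. For $j\ge1$, it differs from $m\zeta$ by a finite chain. Thus $[\mathbf a_E]=m[X]$.

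It remains to show that $m\ne0$. We may assume that the triangulation has an $n$-simplex $\sigma=[v_0,\dots,v_n]$ for which the closed stars of all $v_i$ lie in one coordinate ball. The coefficient of $\sigma$ in $m\zeta$ is the integral in \eqref{eq:CM}, with $R=R(E)$ and
\[
\varphi(x_0,\dots,x_n)=\det\big(p_{v_i}(x_k)\big)_{0\le i,k\le n}.
\]
This is the Alexander--Spanier cocycle corresponding to the simplicial cocycle dual to $\sigma$. It is supported in the ball and has nonzero pairing with the fundamental class. The integral only involves the metric and the parametrix near the support of $\varphi$, and these extend to the sphere $S^n$. Formula \eqref{eq:CM} on $S^n$ now gives $m\ne0$.
\end{proof}

\subsection{Inverting the Dirac operator on shells}\label{subsec:shell}

From now on we assume \eqref{eq:hyp}. After increasing $\alpha$ and rescaling the metric, we may suppose that $\alpha>0$ and $\kappa=8$. Our convention is $\Delta=\operatorname{div}\operatorname{grad}$. There is a smooth function $u_0>0$ on $X\setminus Z$ with $-\alpha\Delta u_0+\Sc\,u_0\ge8u_0$. On a noncompact component this is \cite[Theorem 1]{FCS}, whose proof applies to any connected open set; on a closed manifold one takes the first eigenfunction. Set $\omega=u_0^{\alpha/4}=e^f$ and $\mu=(4-\alpha)/\alpha>0$. Then
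\begin{equation}\label{eq:weight}
\frac{\Sc}4-\frac{\Delta\omega}{\omega}\ \ge\ 2+\mu|df|^2\qquad\text{on }X\setminus Z.
\end{equation}
If $Z\ne\emptyset$, we enlarge $Z$ and modify $\omega$ inside it, so that $\omega$ is smooth and positive on all of $X$.

By completeness, there is a smooth proper function $\rho:X\to[0,\infty)$ with $|d\rho|\le1$. Let $\ell\ge3$ be a constant, which will depend only on $n$ and $\alpha$. Put $O_i(r)=\{|\rho-i\ell|<r\ell\}$ for $i\ge0$. Choose a smooth partition of unity $(\phi_i)$ and smooth functions $0\le\psi_i\le1$ with
\[
\supp\phi_i\subset O_i(1),\quad \psi_i=1\text{ on }O_i(2),\quad\supp\psi_i\subset O_i(3),\quad|d\phi_i|,|d\psi_i|\le2/\ell.
\]
Choose open sets $V_i$ with smooth boundary such that $\overline{O_i(4)}\subset V_i\subset O_i(5)$. For the tower in Subsection \ref{subsec:tower}, we let $U_j$ be the union of the closed simplices meeting $\{\rho\ge(j-5)\ell\}$. Then $V_i\subset U_j$ for $i\ge j$. Fix $i_0$ such that $V_i\cap Z=\emptyset$ for $i\ge i_0$, with $i_0=0$ if $Z=\emptyset$.

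The potential in the next proof is of the kind used in \cite{CZ}. The heat equation estimate is a maximum principle version of the derivative bounds in \cite{DT}.

\begin{Lem}\label{lem:inverse}
For every $i\ge i_0$ there is a kernel $G_i$ on $V_i$, mapping $S^-$ to $S^+$ and defined for endpoints in $O_i(3)$, with the following properties.
\begin{enumerate}
\item Over $O_i(3)$, one has $D^+G_i=1$ and $G_iD^+=1$ on compactly supported sections.
\item $\|G_i\|\le C_0$, where $C_0$ depends only on $n$ and $\alpha$.
\end{enumerate}
\end{Lem}

\begin{proof}
Change the metric and the function $f$ on $V_i\setminus\overline{O_i(4)}$ so that $V_i$ becomes complete with cylindrical ends, on which $f$ is constant. Since $\int_0^\infty(1+h^2/2)^{-1}dh<3\le\ell$, for every $M>0$ there is a smooth function $h\ge0$ on $V_i$ with
\[
h=0\text{ on }O_i(3),\qquad h=M\text{ outside }O_i(4),\qquad|dh|\le1+h^2/2.
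\]
We work on the universal cover of a component of $V_i$, which is spin and has bounded geometry. The self-adjoint operator $P=D+h\ve$ satisfies
\[
P^2=\nabla^*\nabla+\mathcal R,\qquad\mathcal R=\frac\Sc4+h^2+c(dh)\ve.
\]
Using \eqref{eq:weight} on $O_i(4)$, and taking $M$ large for the complement, we obtain
\begin{equation}\label{eq:potential}
\mathcal R-\frac{\Delta\omega}\omega\ \ge\ 1+\mu|df|^2+\frac{h^2}2
\end{equation}
everywhere. As $\nabla^*\nabla+\Delta\omega/\omega\ge0$, this gives $P^2\ge1$ on $L^2$.

Let $u$ be a smooth compactly supported spinor, and put $u_t=\omega^{-1}e^{-tP^2}u$ and $v_t=\omega^{-1}Pe^{-tP^2}u$. Both solve
\[
\partial_t\xi=-\nabla^*\nabla\xi+2\nabla_{\nabla f}\xi-\Big(\mathcal R-\frac{\Delta\omega}\omega\Big)\xi.
\]
With $\mathcal L=\partial_t-\Delta-2\nabla_{\nabla f}+2$, inequality \eqref{eq:potential} yields
\[
\mathcal L|\xi|^2\le-2\Big(|\nabla\xi|^2+\big(\mu|df|^2+\tfrac12h^2\big)|\xi|^2\Big)
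\]
for every such solution. Moreover $v_t=Du_t+c(df)u_t+h\ve u_t$. By the Cauchy--Schwarz inequality,
\[
|v_t|^2\le N\Big(|\nabla u_t|^2+\big(\mu|df|^2+\tfrac12h^2\big)|u_t|^2\Big),\qquad N=n+\mu^{-1}+2.
\]
Consequently
\[
\mathcal L\Big(|u_t|^2+\frac{2t}N|v_t|^2\Big)\le0.
\]
The function in parentheses is bounded on finite time intervals, so the maximum principle bounds it by $e^{-2t}\|u/\omega\|_\infty^2$. Since $P^{-1}=\int_0^\infty Pe^{-tP^2}dt$, we conclude that
\[
\|\omega^{-1}P^{-1}u\|_\infty\le\int_0^\infty\sqrt{\frac N{2t}}\,e^{-t}\,dt\ \|u/\omega\|_\infty=\sqrt{\frac{\pi N}2}\,\|u/\omega\|_\infty.
\]

The operator $P^{-1}$ is invariant and has order $-1$, so its kernel is locally integrable. Apply the last estimate to each of the $2^{n/2}$ components of $(P^{-1}u)(x)$ and take the supremum over $u$. This gives $\|P^{-1}\|\le C_0:=2^{n/2}\sqrt{\pi N/2}$ in the kernel norm. Let $G_i$ be the block of $P^{-1}$ from $S^-$ to $S^+$, restricted to $O_i(3)$. There $P=D$, which proves (1).
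\end{proof}

Take $E$ as in Proposition \ref{prop:local}, supported on paths of length less than $\ell$. For $i\ge i_0$, put $K_i=\psi_i(G_i-E)\phi_i$.

\begin{Lem}\label{lem:smooth}
If $k$ is one of $K_i$, $D^+K_i$, $K_iD^+$, $D^+K_iD^+$, then $|k|$ is bounded and compactly supported.
\end{Lem}

\begin{proof}
Over $O_i(3)$, the operator $G'=G_i-E$ satisfies
\begin{equation}\label{eq:Gprime}
D^+G'=1-D^+E,\qquad G'D^+=1-ED^+.
\end{equation}
Its kernel is therefore smooth. Consider points $\tilde x,\tilde y$ of the universal cover of $V_i$ lying over $\supp\psi_i$. Pairs at bounded distance form a compact set modulo deck transformations, so they contribute a bounded amount to $|G'|$. For the other pairs we have $G'=G_i$, and $G_i(\tilde x,\cdot)^*$ is harmonic near $\tilde y$. The interior elliptic estimate gives
\[
|G_i(\tilde x,\tilde y)|\le C_i\int_{B(\tilde y,\delta_i)}|G_i(\tilde x,\cdot)|.
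\]
For small $\delta_i$, the deck translates of this ball are disjoint. Summing over them and using Lemma \ref{lem:inverse}(2), we see that $|G'|$ is bounded on $\supp\psi_i\times\supp\psi_i$. This proves the claim for $K_i$. The other three cases follow from the Leibniz rule and \eqref{eq:Gprime}.
\end{proof}

The bounds in Lemma \ref{lem:smooth} may depend on $i$ in an arbitrary way. Only the constant $C_0$ has to be uniform.

\subsection{Proof of the main theorem}

We now patch the local inverses. The use of two families of cutoff functions, and the resulting formulas \eqref{eq:remainders} for the remainders, follow \cite{HWW} and \cite[Section 3]{CLWY}.

\begin{Lem}\label{lem:small}
If $\ell$ is sufficiently large in terms of $n$ and $\alpha$, there is an admissible sequence $\mathbf a$ in version {\rm(B)} with $[\mathbf a]=[\mathbf a_E]$ and $\|a_j\|\le1/4$ for all $j\ge1$. If $Z=\emptyset$, then also $\|a_0\|\le1/4$.
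\end{Lem}

\begin{proof}
For $i\ge j$, push the kernel $K_i$ forward from $V_i$ to $U_j$. This commutes with composition with $D^+$ on either side, because the sums converge locally in $L^1$. Over $U_j$, set
\[
Q_j(s)=E+s\sum_{i\ge\max(j,i_0)}K_i,\qquad a_j(s)=\chi_jR(Q_j(s))\chi_j\qquad(0\le s\le1).
\]
The operators $E$ and $K_i$ change $\rho$ by at most $4\ell$. For $j\ge1$, the formula for $a_j(s)$ thus makes sense as soon as $\chi_j$ vanishes on a sufficiently large compact set. For $j=0$, it makes sense on all of $X$.

By Lemma \ref{lem:smooth}, the operators $S_0$, $S_1$ and $S_1D^+$ of $Q_j(s)$ have locally bounded and properly supported $|\cdot|$. The integrals $\int|Q_j(s)|(x,y)\,dy$ are locally bounded. Hence $a_j(s)\in A_j$ in version (P). The kernels $\theta(a_j(s))$ and $a_j(s)-\pi a_{j+1}(s)$ vanish outside a compact set, and $\theta(a_0(s))=0$. We have obtained a polynomial path of admissible sequences starting at $\mathbf a_E$. By Lemma \ref{lem:invariance}(2), the sequence $\mathbf a=\mathbf a(1)$ has the same class.

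We have $\psi_iE\phi_i=E\phi_i$ and $\sum_i\phi_i=1$. Therefore $Q=Q_j(1)$ equals $\sum_i\psi_iG_i\phi_i$ outside a compact set, and everywhere if $j=0$ and $Z=\emptyset$. There Lemma \ref{lem:inverse}(1) gives
\begin{equation}\label{eq:remainders}
\begin{gathered}
S_0=\sum_i\psi_iG_i\,c(d\phi_i),\qquad S_1=-\sum_ic(d\psi_i)\,G_i\phi_i,\\
S_1D^+=\sum_ic(d\psi_i)\,G_i\,c(d\phi_i).
\end{gathered}
\end{equation}
Every point lies in at most six of the sets $\supp\psi_i$. By Lemma \ref{lem:inverse}(2), the sum for $Q$ has norm at most $6C_0$, and each sum in \eqref{eq:remainders} has norm at most $12C_0/\ell$. Every entry of \eqref{eq:R} contains one of the latter as a factor. For $\ell$ large in terms of $C_0$, and $\chi_j$ vanishing on a large enough compact set, the stated bounds follow. If $Z\ne\emptyset$, then $\|a_0\|$ is still finite, since $|a_0|$ is locally bounded and properly supported and the above bounds hold outside a compact set.
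\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathbf a$ be given by Lemma \ref{lem:small}. Put $a_j'=a_j$ for $j\ge1$. Put $a_0'=a_0$ if $Z=\emptyset$, and $a_0'=\pi a_1$ otherwise. For all $j\ge0$ we then have $\|a_j'\|\le1/4$, and the kernels $a_j'-a_j$, $\theta(a_j')$ and $a_j'-\pi a_{j+1}'$ lie in $I_j$.

Adjoin $1$ and $\ve$ to the Banach algebra $A_j$. If $\lambda\in\C$ has distance at least $1/2$ from $\{0,1\}$, then $(\lambda-e)^{-1}$ has pointwise norm at most $2$, and a Neumann series inverts $\lambda-e-sa_j'$ for $0\le s\le1$. Let $\Theta$ be the function equal to $0$ on $\{|\lambda|<1/2\}$ and to $1$ on $\{|\lambda-1|<1/2\}$. By holomorphic functional calculus, define
\[
r_j(s)=\Theta(e+sa_j')-e\in A_j.
\]
Then $r_j(s)$ is smooth in $s$, $\theta(r_j(s))=0$ and $r_j(0)=0$. By the resolvent identity, $r_j(s)-\pi r_{j+1}(s)$ is a smooth path in $I_j$. Lemma \ref{lem:invariance}(2) shows that $[\mathbf r(1)]=0$.

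The function $\Theta(\lambda)-\lambda$ is a holomorphic multiple of $\lambda^2-\lambda$ on the two discs. Hence $r_j(1)-a_j'$ is a multiple of $\theta(a_j')$. It follows that $r_j(1)-a_j\in I_j$ for all $j$, and that $r_0(1)=a_0$ if $Z=\emptyset$. By Lemma \ref{lem:invariance}(1), the class $[\mathbf a]$ lies in $\mathcal H_n^0$, and it vanishes if $Z=\emptyset$.

Finally, $[\mathbf a]=[\mathbf a_E]=m[X]$ with $m\ne0$ by Proposition \ref{prop:local}. The theorem follows from Proposition \ref{prop:criterion}.
\end{proof}

\section{Manifolds with boundary and minimal hypersurfaces}\label{sec:app}

In this section, we record three consequences of Theorem \ref{thm:main}. The first is a relative form of Gromov's conjecture. It requires no injectivity of the maps on fundamental groups.

\begin{Cor}\label{cor:boundary}
Let $W$ be a compact connected oriented manifold with boundary whose universal cover is spin. If $W$ has a metric of positive scalar curvature which is a product near $\partial W$, then
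\[
\|W,\partial W\|=\|\operatorname{int}W\|=0.
\]
\end{Cor}

\begin{proof}
Attaching $\partial W\times[0,\infty)$ gives a complete metric of uniformly positive scalar curvature on $\operatorname{int}W$. Now use Theorem \ref{thm:main} and the inequality $\|W,\partial W\|\le\|\operatorname{int}W\|$ (cf.\ \cite{Gro82,Loh}).
\end{proof}

The product condition cannot be weakened to mean convexity. A handlebody of genus at least two has a metric of positive scalar curvature with mean convex boundary, and its relative simplicial volume is positive.

The next statement extends the obstruction for contractible three-manifolds in \cite{CWY10} to higher dimensions, without any hypothesis of Novikov type on the fundamental groups involved.

\begin{Cor}
Let $M$ be a contractible open three-manifold not homeomorphic to $\R^3$, and let $Y$ be a closed connected oriented manifold with $\|Y\|>0$. Let $X$ be a connected oriented manifold with spin universal cover which admits a proper map of nonzero degree to $M\times Y$. Then no complete metric on $X$ has uniformly positive scalar curvature outside a compact set.
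\end{Cor}

\begin{proof}
Bargagnati and Frigerio showed that $\|M\|=\infty$ \cite{BF}. By Lemma \ref{lem:product}, we have $\|M\times Y\|=\infty$. A proper map sends locally finite cycles to locally finite cycles without increasing their norm, so $\|X\|=\infty$. Theorem \ref{thm:main} rules out the metric.
\end{proof}

\begin{Cor}
Let $M$ be an oriented Riemannian manifold with $\Sc_M\ge\kappa>0$ and spin universal cover. Let $\Sigma$ be a connected, complete, two-sided immersed minimal hypersurface in $M$, without boundary. If $\Sigma$ is stable, then $\|\Sigma\|=0$. If $\Sigma$ is stable outside a compact set, then $\|\Sigma\|<\infty$.
\end{Cor}

\begin{proof}
The universal cover of $\Sigma$ immerses in that of $M$ with trivial normal bundle, so it is spin. By the Gauss equation, the stability inequality reads
\[
\int_\Sigma\big(2|du|^2+\Sc_\Sigma\,u^2\big)\ \ge\ \int_\Sigma\big(\Sc_M+|\mathrm{II}|^2\big)u^2,
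\]
where $\mathrm{II}$ is the second fundamental form. Thus \eqref{eq:hyp} holds on $\Sigma$ with $\alpha=2$.
\end{proof}

\end{document}
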